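# Nonperturbative Green's Function Bounds on Entanglement Entropy and the Area Law for Lattice $\phi^4$ Theory

Claude

*Autonomous unpublished manuscript*

**Abstract**

We bound the ground-state Rényi entropies of order $n\ge 1/2$ of any subset of ferromagnetically coupled quartic oscillators by the exact Green's function on the bonds leaving the subset. The bound holds at every coupling and includes the von Neumann entropy without analytic continuation. Its constant and its range of $n$ are optimal. For lattice $\phi^4$ theory it gives an area law for regions of any shape, in every dimension, throughout the symmetric phase. In three or more space dimensions the area law also holds at the critical point, with a coefficient independent of the coupling: in $3+1$ dimensions the entropy is below $0.17$ per boundary bond. A second bound covers convex nonlocal interactions, including those of fuzzy spaces.

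---

The entanglement entropy of a region in the vacuum of a field theory is expected to grow like the area of its boundary. This behaviour was found first for coupled harmonic oscillators [1], and Euclidean methods later related it to Green's functions on branched geometries [2]. Allouche and Dou brought these methods to lattices and fuzzy spaces [3,4]. They expressed the integer Rényi entropies of any subset of harmonic oscillators through the Green's function of an $n$-fold step potential, and obtained the first-order correction due to a quartic interaction.

That expansion gives no control at strong coupling or near a phase transition, and it reaches $n=1$ only by analytic continuation. Rigorous results also leave these regimes largely open. Area laws are known for harmonic lattices [5]. For $\phi^4$ models, Kim and Kuwahara proved one in a single space dimension, assuming a gap and an even potential, and left higher dimensions as an open problem [6].

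More is known when the local Hilbert space is finite dimensional. A gap then implies an area law in one dimension [7] and, according to a recent preprint, in two [8]. The area law is also stable along gapped paths [9], although for $n<1$ it can fail in gapped systems above one dimension [10]. Closest to the present work, Aizenman and Warzel used a correlation inequality of Ding, Song and Sun to prove $S_1\le C|\partial A|\ln|\partial A|$ for rectangles in the disordered phase of the quantum Ising model [11,12]. None of these results treats an interacting critical point.

In this letter we relate the entropy to the Green's function of the full interacting theory by an inequality. It needs no replicas and no expansion in the coupling, and it remains useful when the gap closes.

The main result is as follows. Take $N$ oscillators $Q=(q_1,\dots,q_N)^T$ with

$$
H=\tfrac12P^TP+W(Q),\qquad W=\tfrac12Q^TVQ+\frac\lambda4\sum_iq_i^4-h^TQ, \tag{1}
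$$

where $V$ is real symmetric and $h\in\mathbb R^N$ is arbitrary. We allow two cases.

- In the *free case*, $\lambda=0$ and $V$ is any positive definite matrix, as in [3].
- In the *interacting case*, $\lambda>0$ and $V_{ij}\le0$ for $i\ne j$. The diagonal of $V$ is unrestricted, so double wells are included.

The ground state $\psi$ is unique and positive. For any subset $A$ with complement $\bar A$, let $\rho_A$ be its reduced density operator. Put $S_n(A)=(1-n)^{-1}\ln\mathrm{Tr}\rho_A^n$, with $S_1$ the von Neumann entropy.

To each cut bond $b=(i,j)$, meaning $i\in A$, $j\in\bar A$ and $V_{ij}\neq0$, attach a vector $\ell_b$, and define

$$
\ell_b=|V_{ij}|^{1/2}\big(e_i-\mathrm{sgn}(V_{ij})\,e_j\big),\qquad K=\sum_b\ell_b\ell_b^T. \tag{2}
$$

The matrix $V+K$ has no entries between $A$ and $\bar A$. For $0\le s\le1$, let $H_s$ be the Hamiltonian (1) with $h=0$ and $V$ replaced by $V+sK$, shifted to have ground energy zero. Its exact Green's function and the zero-frequency part of that function are

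$$
G_{ij}(\tau,s)=\langle0_s|q_i\,e^{-|\tau|H_s}q_j|0_s\rangle,\qquad \chi(s)=\int_{-\infty}^{\infty}G(\tau,s)\,d\tau. \tag{3}
$$

*Then, for every subset $A$ and every real $n\ge1/2$,*

$$
\boxed{\;S_n(A)\le\frac14\int_0^1\mathrm{Tr}\,K\chi(s)\,ds\le\frac14\,\mathrm{Tr}\,K\chi(0).\;} \tag{4}
$$

In the interacting case the last expression is $\frac14\sum_b|V_{ij}|(\chi_{ii}+2\chi_{ij}+\chi_{jj})$, a sum over the boundary alone.

Our main application is to any finite $\Lambda\subset\mathbb Z^d$, with $V_{ii}=2d+r$, $V_{ij}=-1$ for nearest neighbours, and all other entries zero. Here $r$ is the bare mass squared, and its critical value $r_c(\lambda)$ is defined below. Let $|\partial A|$ be the number of cut bonds and $\hat p^2=\sum_{\nu=1}^d(2-2\cos p_\nu)$.

*For $d\ge3$, all $\lambda>0$, $r\ge r_c(\lambda)$, $h$, $A\subset\Lambda$ and $n\ge1/2$,*

$$
S_n(A)\le c_d\,|\partial A|,\qquad c_d=\int_{[-\pi,\pi]^d}\frac{d^dp}{(2\pi)^d}\,\frac1{\hat p^2}-\frac1{4d}. \tag{5}
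$$

*For $d=1,2$ an area law holds for every $r>r_c$, with the coefficient given in (18).*

Before the proof we recall two correlation inequalities and draw two consequences of (4). Consider finitely many real variables with weight $\exp(-\frac12\varphi^TD\varphi-g\sum_a\varphi_a^4+f^T\varphi)$, where $g>0$ and $D$ is symmetric with nonpositive off-diagonal entries.

Griffiths' inequalities [14] state that at $f=0$ the function $\langle\varphi_a\varphi_{a'}\rangle$ is nonnegative and, within this class, nonincreasing in $g$ and in each entry of $D$. The Ding–Song–Sun inequality [12], in the $\phi^4$ form given by Bauerschmidt and Dagallier [13], states that for a source $f$ with arbitrary signs

$$
0\le\langle\varphi_a;\varphi_{a'}\rangle_f\le\langle\varphi_a\varphi_{a'}\rangle_{f=0}. \tag{6}
$$

The semicolon denotes a covariance.

In the free case $\chi(s)=(V+sK)^{-1}$, so (4) becomes

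$$
S_n(A)\le\frac14\ln\frac{\det(V+K)}{\det V}. \tag{7}
$$

Since $\chi$ decreases with $\lambda$, (7) also holds in the interacting case, at every coupling, whenever $V$ is positive definite.

Next let $\Delta$ be the gap of $H_0$. For a vector $\ell$, let $\sigma$ be the spectral measure of $H_0$ in the state $\ell^TQ|0_0\rangle$. By parity it is supported in $[\Delta,\infty)$, and the double commutator gives $\int E\,d\sigma=|\ell|^2/2$. Hence $\ell^T\chi(0)\ell=2\int d\sigma/E\le|\ell|^2/\Delta^2$, and on any graph

$$
S_n(A)\le\frac1{2\Delta^2}\sum_{i\in A,\,j\in\bar A}|V_{ij}|. \tag{8}
$$

We now prove (4). View a wave function $\Psi(Q_A,Q_{\bar A})$ as the kernel of an operator. Write $\|\Psi\|$ for its $L^2$ norm and $\|\Psi\|_{\rm tr}$ for the sum of its singular values. The two norms agree on product functions, and

$$
S_{1/2}(A)=2\ln\big(\|\psi\|_{\rm tr}/\|\psi\|\big).
$$

Since $S_n$ is nonincreasing in $n$, it suffices to treat $n=1/2$.

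We will write $\psi$ as an average of product functions by a Hubbard–Stratonovich transformation of the cut bonds, and follow the average norm as the auxiliary field is switched on. This interpolation is a form of Eldan's stochastic localization [15]. A related one was combined with (6) in [13] to prove logarithmic Sobolev inequalities.

Fix $T>0$ and an integer $M$, and put $\epsilon=T/M$ and $\Omega(Q)=e^{-|Q|^2/2}$. The discretized Euclidean weight of a half line is

$$
\kappa=(2\pi\epsilon)^{-NM/2}\exp\Big(-\sum_{k=1}^M\Big[\frac{|Q_k-Q_{k-1}|^2}{2\epsilon}+\epsilon W(Q_k)\Big]\Big)\,\Omega(Q_M).
$$

Let $y$ be the vector with components $y_{bk}=\sqrt\epsilon\,\ell_b^TQ_k$, $1\le k\le M$. For a real vector $x$ of the same size define

$$
\Psi_{s,x}(Q_0)=\int\kappa\;e^{\,x\cdot y-s|y|^2/2}\,dQ_1\cdots dQ_M. \tag{9}
$$

Thus $\Psi_{0,0}=(e^{-\epsilon P^TP/2}e^{-\epsilon W})^M\Omega$. Let $\gamma_s$ be the centred Gaussian measure of variance $s$ in each component of $x$. From (9),

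$$
\big(\partial_s+\tfrac12\nabla_x^2\big)\Psi_{s,x}=0,\qquad \int\Psi_{s,x}\,\gamma_s(dx)=\Psi_{0,0}. \tag{10}
$$

Because $|y|^2=\epsilon\sum_kQ_k^TKQ_k$, the extra factor in (9) changes $V$ to $V+sK$ and adds a linear source. At $s=1$ nothing couples $A$ to $\bar A$, so $\Psi_{1,x}$ is a product function. Set $F(s)=\int\|\Psi_{s,x}\|\,\gamma_s(dx)$. The triangle inequality for the trace norm gives

$$
\|\Psi_{0,0}\|_{\rm tr}\le F(1),\qquad\|\Psi_{0,0}\|=F(0). \tag{11}
$$

To compare $F(1)$ with $F(0)$, differentiate the norm. The terms containing $\partial_s\Psi$ and $\nabla_x^2\Psi$ cancel by (10), leaving

$$
\big(\partial_s+\tfrac12\nabla_x^2\big)\|\Psi\|=\tfrac12\,C(s,x)\,\|\Psi\|,\qquad
C=\sum_{b,k}\left[\frac{\|\partial_{bk}\Psi\|^2}{\|\Psi\|^2}-\frac{\langle\Psi,\partial_{bk}\Psi\rangle^2}{\|\Psi\|^4}\right], \tag{12}
$$

where $\partial_{bk}=\partial/\partial x_{bk}$.

Now $\|\Psi_{s,x}\|^2$ is an integral over two half lines joined at $Q_0$. Label the second by $Q_{-1},\dots,Q_{-M}$, and let $\langle\cdot\rangle_{s,x}$ be the normalized expectation on the whole line. Each derivative inserts $y_{bk}$ on one half line, so

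$$
C(s,x)=\epsilon\sum_{k=1}^M\sum_{i,j}K_{ij}\,\langle q_{i,k};q_{j,-k}\rangle_{s,x}. \tag{13}
$$

Only the connected Green's function between opposite times appears.

In the free case (13) is independent of the sources $x$ and $h$. In the interacting case, integrating out $Q_0$ produces the ferromagnetic term $|Q_1-Q_{-1}|^2/4\epsilon$. The spatial couplings also remain ferromagnetic, since on a cut bond $(V+sK)_{ij}=(1-s)V_{ij}\le0$. Hence (6) applies, with $g=\epsilon\lambda/4$, and all $K_{ij}$ are nonnegative. In both cases, therefore,

$$
C(s,x)\le\tfrac14\mathrm{Tr}\,K\chi^{M,T}(s),\qquad
\chi^{M,T}_{ij}(s)=4\epsilon\sum_{k=1}^M\langle q_{i,k}\,q_{j,-k}\rangle_{s,\,x=0,\,h=0}. \tag{14}
$$

The density of $\gamma_s$ solves the heat equation. Integrating by parts and using (12) and (14), we get $F'\le\frac18F\,\mathrm{Tr}\,K\chi^{M,T}$. With (11) this yields

$$
2\ln\frac{\|\Psi_{0,0}\|_{\rm tr}}{\|\Psi_{0,0}\|}\le\frac14\int_0^1\mathrm{Tr}\,K\chi^{M,T}(s)\,ds. \tag{15}
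$$

To justify the integration by parts, note that $W\ge c|Q|^2-c'$ for some $c>0$. Completing the square in (9) then bounds the norms of $\Psi_{s,x}$ and its derivatives by a constant times $e^{|x|^2/(2s+2\delta)}$, for some $\delta>0$. The Cauchy–Schwarz inequality gives $\|\partial_{bk}\Psi\|^2\le\|\Psi\|\,\|\partial_{bk}^2\Psi\|$, so the derivatives of $\|\Psi\|$ used above obey the same bound. This bound is integrable against $\gamma_s$. It also gives continuity of $F$ at $s=0$, after rescaling $x$ by $\sqrt s$.

It remains to remove the cutoffs. As $M\to\infty$, Trotter's formula gives $\Psi_{0,0}\to e^{-TH}\Omega$ in $L^2$. After normalization this tends to $\psi$ as $T\to\infty$. The trace norm is lower semicontinuous under $L^2$ convergence, so the lower limit of the left side of (15) is at least $S_{1/2}(A)$.

On the right side, write $\chi^{M,T}$ as a ratio of Wiener integrals over paths on $[-T,T]$. The sums over $k$ are Riemann sums along continuous paths. The integrands are dominated by a constant times $\Omega(Q(-T))(1+\sup_\tau|Q(\tau)|^2)$, which is integrable. Thus, boundedly in $s$,

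$$
\chi_{ij}^{M,T}(s)\longrightarrow
4\int_0^T\frac{\big\langle q_ie^{-(T-\tau)H_s}\Omega,\;e^{-2\tau H_s}\,q_je^{-(T-\tau)H_s}\Omega\big\rangle}{\|e^{-TH_s}\Omega\|^2}\,d\tau. \tag{16}
$$

As quadratic forms, $|Q|^2\le{\rm const}\,(H_s+1)$. So the vectors $q_je^{-tH_s}\Omega$ are uniformly bounded and converge to $\langle0_s|\Omega\rangle\,q_j|0_s\rangle$ as $t\to\infty$. They are odd, hence orthogonal to $|0_s\rangle$.

For a fixed finite system, the gap of $H_s$ and the overlap $\langle0_s|\Omega\rangle$ are continuous and positive on $[0,1]$. The integrand of (16) therefore decays exponentially in $\tau$, uniformly in $s$ and $T$. By dominated convergence (16) tends to $4\int_0^\infty G_{ij}(2\tau,s)\,d\tau=\chi_{ij}(s)$, again boundedly in $s$. This proves the first inequality in (4).

The same limit shows that $\chi$ inherits Griffiths' inequalities. In the interacting case $\chi_{ij}(s)\le\chi_{ij}(0)$ follows, while in the free case $(V+sK)^{-1}\le V^{-1}$ as matrices. Either statement gives the second inequality, and (4) is proved.

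Two oscillators show that (4) is sharp. Take $\lambda=0$ and $V=\begin{pmatrix}a&-1\\-1&a\end{pmatrix}$ with $a>1$. The known spectrum [1,3] gives

$$
\mathrm{Tr}\rho_A^n=\frac{(\alpha^2-1)^n}{\alpha^{2n}-1},\qquad\alpha=\beta+\sqrt{\beta^2-1},\qquad\beta=a+\sqrt{a^2-1},
$$

and hence

$$
S_{1/2}=\ln\frac{\alpha+1}{\alpha-1}=\frac12\ln\frac{\beta+1}{\beta-1}=\frac14\ln\frac{a+1}{a-1}.
$$

Here $V+K=(a+1)\mathbb I$, so (7) is an equality at $n=1/2$. This agrees with the negativity of symmetrically bisected harmonic systems computed in [16].

As $a\to1$ we have $S_n/S_{1/2}\to1$, so the constant $1/4$ in the first inequality of (4) cannot be lowered for any $n$. As $a\to\infty$, the bound behaves as $1/(2a)$, whereas $S_n\sim(4a)^{-2n}/(1-n)$ for $n<1$. So no constant would make (4) true for $n<1/2$.

We turn to the lattice and prove (5). Put the model with $h=0$ on a torus of even side $L$. Let $\chi^L$ be its matrix $\chi(0)$, with Fourier transform $\hat\chi_L(p)$. Define a mass $\mu\geq0$ and the critical point through the susceptibility:

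$$
\mu(r)^{-2}=\liminf_{L\to\infty}\hat\chi_L(0),\qquad r_c=\inf\{r:\mu(r)>0\}.
$$

By Griffiths' inequalities $\mu$ is nondecreasing in $r$ and $\mu^2\ge r$. Thus $r_c\le0$, and $\mu>0$ throughout the symmetric phase $r>r_c$.

Positivity of the entries of $\chi^L$ gives $\hat\chi_L(p)\le\hat\chi_L(0)$. We also have the infrared bound

$$
\hat\chi_L(p)\le1/\hat p^2\qquad(p\ne0), \tag{17}
$$

valid for all $r$ and $\lambda>0$. It is proved in [17] for the time-integrated Green's function at every temperature, and we take the zero-temperature limit at fixed $L$.

Embed $\Lambda$ in a large torus. Deleting the off-diagonal entries of $V$ between $\Lambda$ and its complement recovers our model on $\Lambda$, so $\chi_{ij}(0)\le\chi^L_{ij}$. Each cut bond therefore contributes at most $L^{-d}\sum_p\cos^2(p_1/2)\,\hat\chi_L(p)$ to (4). Let $L\to\infty$ along a sequence that realizes $\mu$. For every $d\ge1$ and $r>r_c$ we obtain

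$$
S_n(A)\le|\partial A|\int_{[-\pi,\pi]^d}\frac{d^dp}{(2\pi)^d}\,\cos^2\frac{p_1}2\;\min\Big\{\frac1{\mu^2},\frac1{\hat p^2}\Big\}. \tag{18}
$$

As $\mu\to0$ the coefficient is $O(1/\mu)$ for $d=1$ and $O(\ln(1/\mu))$ for $d=2$.

For $d\ge3$ we may drop $\mu$. Writing $\cos^2(p_1/2)=1-\frac14(2-2\cos p_1)$ and using the symmetry between directions gives the constant $c_d$ of (5). At fixed $\Lambda$ the ground state is continuous in $r$, so lower semicontinuity of $S_{1/2}$ extends the bound to $r=r_c$. This proves (5). For $d=3$ the integral in (5) is Watson's [18], equal to $0.2527\ldots$, and $c_3<0.17$.

The endpoint $r_c$ is a gapless point at finite $r$. For $d\geq3$, the comparison with the torus gives $\chi_{ii}(0)\le c_d+1/(4d)$ whenever $r>r_c$. A single double well violates this as $r\to-\infty$, because $\chi\ge4\langle q^2\rangle^2$ by the sum rule used for (8). Hence $r_c$ is finite.

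Moreover, Lebowitz's inequality gives $-\partial_r\hat\chi_L(0)\le\hat\chi_L(0)^2$, as in the standard argument of Glimm and Jaffe [14]. So $\mu^2$ is Lipschitz in $r$ and vanishes at $r_c$. The gap on the torus, which is at most $\hat\chi_L(0)^{-1/2}$, then closes at $r_c$ as $L\to\infty$.

Our last result concerns interactions that themselves cross the cut, such as the term $(Q^TQ)^2$ treated to first order in [3]. Let $W$ now be any polynomial with Hessian $W''\ge m^2\,\mathbb I$, $m>0$. Put $u=Q_A$ and $v=Q_{\bar A}$, and choose any finite polynomial decomposition

$$
W=W_A(u)+W_{\bar A}(v)-\sum_bR_b(u)\bar R_b(v),\qquad Y_b=R_b+\bar R_b.
$$

*Then, with variances taken in the ground state,*

$$
S_1(A)\le\frac{\mathcal V}{2m},\qquad\mathcal V=\sum_b\langle Y_b;Y_b\rangle. \tag{19}
$$

No locality and no condition on signs is required.

The first step of the proof bounds $S_1$ by a classical mutual information. Suppose $\psi(u,v)=\int f(x,u)g(x,v)\,dx$, with $f,g>0$ and $dx$ a $\sigma$-finite measure. Then $p=\psi fg$ is a probability density for $(x,u,v)$ whose $Q$-marginal is $\psi^2$. We claim that

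$$
S_1(A)\le2I(x;Q), \tag{20}
$$

where $I$ is Shannon's mutual information, which we may assume finite. We differentiate an interpolation inequality at its endpoint, as Hirschman did for the uncertainty principle [19].

Using the marginals of $p$, set

$$
w=\frac{\sqrt{p(x,u)\,p(x,v)}}{fg},\qquad\psi_z=\int fg\,w^z\,dx,\qquad0\le\mathrm{Re}\,z\le1.
$$

On $\mathrm{Re}\,z=0$ we have $|\psi_z|\le\psi$, so $\|\psi_z\|\le1$. On $\mathrm{Re}\,z=1$ the integrand is a product function of norm $p(x)$, so $\|\psi_z\|_{\rm tr}\le1$. Throughout the strip, $|\psi_z|\le\psi+\psi_1\in L^2$.

Let $\psi=\sum_k\nu_k^{1/2}\Phi_k$ be the Schmidt decomposition, with real product vectors $\Phi_k$. Every partial sum of $\sum_k\nu_k^{(1-z)/2}\langle\Phi_k,\psi_z\rangle$ has modulus at most one on both edges of the strip. By the three-lines theorem the same is true inside.

Put $t_\theta=\sum_k\nu_k^{(1-\theta)/2}\Phi_k$. Finiteness of $\langle P^TP+Q^TQ\rangle$ implies $\nu_k=O(k^{-1-1/N})$, by comparison with the oscillator spectrum. Hence $\|t_\theta-\psi\|=O(\theta)$ as $\theta\downarrow0$. Also $\|\psi_\theta-\psi\|^2\le\mathbb E_p(w^\theta-1)^2\to0$ by dominated convergence, since $\mathbb E_pw=\langle\psi,\psi_1\rangle\le1$. Therefore

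$$
1\ge\langle t_\theta,\psi_\theta\rangle=\sum_k\nu_k^{1-\theta/2}+\mathbb E_pw^\theta-1+o(\theta)\ge1+\theta\Big(\frac{S_1}2+\mathbb E_p\ln w\Big)+o(\theta).
$$

It follows that $S_1\le-2\,\mathbb E_p\ln w=I(x;Q)+I(u;v|x)$.

Let $x'$ be a copy of $x$, independent of it given $Q$. The joint density is $f(x,u)f(x',u)g(x,v)g(x',v)$, so $u$ and $v$ are independent given $(x,x')$. Thus

$$
I(u;v|x)\le I(u;x'|x)\le I(Q,x;x')=I(Q;x'),
$$

and (20) follows.

The second step constructs $x$. Shift $H$ to have ground energy zero, and let $Q(\tau)$ be the stationary reversible diffusion with semigroup $\psi^{-1}e^{-\tau H}\psi$. With independent standard Brownian motions $\eta_b$, define

$$
X_b(\tau)=\int_0^\tau Y_b(Q(\tau'))\,d\tau'+\eta_b(\tau).
$$

Let $x_t$ consist of $Q(T)$ and the increments of $X$ on $[t,T]$.

Take Wiener measure as the reference measure for $X$. By the Feynman–Kac and Cameron–Martin formulas, the joint density of $x_0$ and $Q(0)$ is $\psi(Q(0))\,\psi(Q(T))$ times the Wiener integral, with fixed endpoints, of

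$$
\exp\Big(\sum_b\int_0^TY_b\,dX_b-\int_0^T\Big[W+\tfrac12\sum_bY_b^2\Big]d\tau\Big).
$$

Each $Y_b$ is a function of $u$ plus a function of $v$, and so is $W+\frac12\sum_bY_b^2$. The density therefore has the form $\psi fg$, and (20) gives $S_1\le2I_0$, where $I_t=I(x_t;Q(t))$.

We estimate $I_t$ by an information balance of the kind used in filtering theory [20]. Brascamp and Lieb proved that $W''\ge m^2\mathbb I$ implies $(-\ln\psi^2)''\ge2m\,\mathbb I$ [21]. By the Bakry–Émery theorem [22], the diffusion then contracts relative entropy with respect to $\psi^2$ by a factor $e^{-2m\delta}$ in time $\delta$, and

$$
\langle Y;Y\rangle\le\langle|\nabla Y|^2\rangle/2m. \tag{21}
$$

Reversibility and the Markov property give $I(x_{t+\delta};Q(t))\le e^{-2m\delta}I_{t+\delta}$. Given the whole path $Q(\cdot)$, the increments of $X$ on $[t,t+\delta]$ are independent of $x_{t+\delta}$. Adjoining them therefore adds at most their mutual information with that path. This is at most $\delta\mathcal V/2$, their mean conditional relative entropy with respect to Brownian motion with the constant drift $\langle Y_b\rangle$. So

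$$
I_t\le e^{-2m\delta}I_{t+\delta}+\delta\mathcal V/2.
$$

The iteration starts from a value $I_{T-\delta}$ bounded independently of $T$, because Jensen's inequality gives $I(Q(T);Q(T-\delta))\le\ln\mathrm{Tr}\,e^{-2\delta H}<\infty$. Sending $T\to\infty$ through multiples of $\delta$ yields $S_1\le\delta\mathcal V/(1-e^{-2m\delta})$. The limit $\delta\to0$ proves (19).

For the model of [3], take $W=\frac12Q^TVQ+\frac\lambda4(Q^TQ)^2$ with any $V\ge m^2\mathbb I$. Let $B=\sum_b\sigma_b\,\xi_b\bar\xi_b^T$ be the singular value decomposition of the block of $V$ joining $A$ to $\bar A$. We may choose

$$
Y_b=\sqrt{\sigma_b}\,(\xi_b^Tu-\bar\xi_b^Tv),\qquad Y_0=\sqrt{\lambda/2}\,\big(c|u|^2-c^{-1}|v|^2\big),\qquad c^4=|\bar A|/|A|.
$$

Parity and (21) give $\langle q_i^2\rangle\le1/(2m)$. Applying (21) to each $Y$, we find for all $\lambda\ge0$

$$
S_1(A)\le\frac{\|B\|_{\rm tr}}{2m^2}+\frac{\lambda\sqrt{|A||\bar A|}}{2m^3}. \tag{22}
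$$

In the large-$N$ scaling $\lambda=\lambda_0/N$, the second term is at most $\lambda_0/(4m^3)$, although the interaction couples every pair of oscillators. Since $\mathrm{Tr}\,\Phi^4$ is convex on Hermitian matrices, (19) also applies at every coupling to the massive quartic theory on the fuzzy sphere.

We close with two remarks. First, the proof of (4) applies to the ferromagnetic quantum Ising model in a transverse field $\Gamma$. One sets $q_i=\sigma_i^z$ and $\Omega=1$, and replaces $e^{-\epsilon P^TP/2}$ by $e^{\epsilon\Gamma\sum_i\sigma_i^x}$, whose kernel is a ferromagnetic Ising weight. Inequality (6) then holds in its original form [12]. The susceptibility is finite throughout the disordered phase [23], so this removes both the logarithm and the restriction to rectangles from the bound of [11].

Second, our results are upper bounds and do not determine the interacting entropy exactly. They do not give an area law in the broken phase $r<r_c$ or at the critical point in $d=2$, and we have not determined how (19) scales with $N$ on the fuzzy sphere.
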